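\documentclass[11pt, letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb, booktabs, enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sC}{{}^{*}\mathbb{C}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\mg}{\mathbf{g}}
\newcommand{\preo}{\mathcal{T}}
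\newcommand{\se}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathrm{Mtz}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\title{Optimal degree bounds for Hilbert's seventeenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Artin's theorem, a nonnegative polynomial becomes a sum of squares after multiplication by a suitable sum of squares. We show that, in every dimension $n$, a multiplier whose degree is \emph{linear} in the degree of the polynomial suffices. There is a constant $C_n$ with the following properties:
\begin{enumerate}
\item Every nonnegative polynomial of degree $2d$ on $\R^n$ has a multiplier of degree at most $2C_nd$. For every $n\ge3$, the worst-case degree is $\Theta(d)$.
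\item A polynomial that is nonnegative on a strictly feasible basic closed semialgebraic set is a ratio of two elements of the preordering, with degrees linear in the sum of the degrees of the data.
\item On a smooth projective $n$-fold $X$ without real points, there is a nontrivial relation $\sum q_i^2=0$ among real sections of $C_nL$, whenever $L$ is very ample and $L-K_X$ is effective.
\end{enumerate}
The bounds do not depend on the coefficients or on a positivity margin. The best published bound for $n\ge3$ is a tower of five exponentials.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Statement}
The proofs are given in full below, apart from classical results that are stated where they are used. They have not been formalized. The constant $C_n$ comes from a compactness argument and is not explicit. Thus ``optimal'' refers to the dependence on the degree for fixed $n$.

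\section{Introduction}
Write $\Sigma[\x]$ for the sums of squares of real polynomials in $\x=(x_1,\dots,x_n)$. To constraints $\mg=(g_1,\dots,g_m)$ we attach the sets
\[
\se(\mg)=\{\x\in\R^n: g_i(\x)\ge0 \text{ for all } i\},\qquad
\se^\circ(\mg)=\{\x\in\R^n: g_i(\x)>0 \text{ for all } i\},
\]
and, with $g_I=\prod_{i\in I}g_i$, the truncated preordering
\[
\preo(\mg)_k=\Big\{\sum_{I\subseteq\{1,\dots,m\}} g_I\sigma_I \;:\; \sigma_I\in\Sigma[\x],\ \deg(g_I\sigma_I)\le 2k\Big\}.
\]
A polynomial that is nonnegative on $\se(\mg)$ need not lie in any $\preo(\mg)_k$. It does after multiplication by a suitable polynomial.

\begin{theorem}[Artin \cite{Art27} for $m=0$; Krivine \cite{Kri64}, Stengle \cite{Ste74}]\label{thm:artin}
Suppose that $\se^\circ(\mg)\neq\emptyset$ and that $p\ge0$ on $\se(\mg)$. For some $k$, there is a nonzero $a\in\preo(\mg)_k$ with $ap\in\preo(\mg)_k$.
\end{theorem}

\subsection{Degree bounds with and without denominators}
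On compact sets, the multiplier $a$ can be avoided if $p$ is replaced by $p+\e$ \cite{Sch91}. The degree then grows as $\e\to0$, and its worst-case order was recently determined by Taveira Blomenhofer et al.\ \cite{TB+26}. It is $\log(1/\e)/\sqrt\e$ in general, and $\e^{-1/4}$ for Archimedean descriptions satisfying a constraint qualification.

Theorem~\ref{thm:artin} needs neither a margin $\e$ nor compactness, and $k$ can be bounded independently of the coefficients. The corresponding quantitative problem is the effective form of Hilbert's seventeenth problem. Let $\kappa(n,d)$ be the least $k$ such that every nonnegative polynomial $p$ of degree at most $2d$ on $\R^n$ satisfies $\sigma p\in\Sigma[\x]$ for some nonzero $\sigma\in\Sigma[\x]$ of degree at most $2k$.

\begin{question}\label{question}
How fast does $\kappa(n,d)$ grow with $d$? More generally, how large must $k$ be in Theorem~\ref{thm:artin}?
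\end{question}

\subsection{State of the art}
\subsubsection{Upper degree bounds.}
Hilbert \cite{Hil93} proved that $\kappa(2,d)=O(d^2)$. Blekherman, Smith and Velasco \cite{BSV19} found sharp bounds for multipliers on projective curves, in terms of the degree and the genus. Together with Sinn \cite{BSSV24}, they treated several classes of surfaces, with quadratic bounds for ruled surfaces. For arbitrary $n$, the first elementary recursive bound is due to Lombardi, Perrucci and Roy \cite{LPR20}. For a polynomial of degree $d$, it reads
\[
2^{2^{2^{d^{4^n}}}} .
\]

\subsubsection{Lower degree bounds.}
The known obstructions are much smaller. Blekherman, Gouveia and Pfeiffer \cite{BGP16} showed that $\kappa(n,2)$ grows at least linearly in $n$. Reznick \cite{Rez05} showed that, outside Hilbert's cases, no finite list of multipliers serves all nonnegative forms of a given degree. So the multiplier has to be adapted to $p$.

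\subsection{Comparison to new results}
Table~\ref{tab:sota} sets the bounds of this paper beside the earlier ones.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}lll@{}}
\toprule
Setting & Published upper bound & \textbf{This work}\\
\midrule
$\R^2$ & $O(d^2)$ \cite{Hil93} & $O(d)$\\
$\R^n$, $n\ge3$ & tower of five exponentials \cite{LPR20} & $\Theta(d)$\\
$\se(\mg)\subseteq\R^n$, strictly feasible & tower of five exponentials \cite{LPR20} & $O(d)$\\
\bottomrule
\end{tabular}
\caption{Degree of the multiplier. In the last row, $d$ is the sum of the degrees of $p,g_1,\dots,g_m$. The implied constants depend only on $n$.}
\label{tab:sota}
\end{table}

\section{Contributions}
We answer Question~\ref{question} by a linear upper bound and a matching example. The upper bound follows from a theorem about varieties without real points.

\subsection{Effective Artin: Globally nonnegative polynomials}

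\begin{theorem}[$\R^n$, upper bound]\label{thm:upper}
For every $n\ge1$ there is a constant $C_n$ such that $\kappa(n,d)\le C_nd$ for all $d\ge1$. In particular, every nonnegative polynomial of degree $2d$ is a sum of squares of rational functions whose numerators and denominators have degree $O_n(d)$.
\end{theorem}

The lower bound repeats a classical local obstruction at every point of a grid.

\begin{example}\label{ex:grid}
The Motzkin form $\M=x_1^4x_2^2+x_1^2x_2^4+x_3^6-3x_1^2x_2^2x_3^2$ is nonnegative and is not a sum of squares. With $\phi(t)=(t-1)(t-2)\cdots(t-j)$, the polynomial $p_j=\M(\phi(x_1),\phi(x_2),\phi(x_3))$ is nonnegative of degree $6j$.
\end{example}

\begin{theorem}[$\R^n$, lower bound]\label{thm:lower}
Let $n\ge3$. If $0\ne\sigma\in\Sigma[\x]$ and $\sigma p_j\in\Sigma[\x]$, then $\deg\sigma\ge2j$. Hence $\kappa(n,d)\ge\lfloor d/3\rfloor$.
\end{theorem}

\subsection{Effective Krivine--Stengle: Semialgebraic sets}

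\begin{theorem}[Semialgebraic sets, upper bound]\label{thm:sets}
For every $n\ge1$ there is a constant $C_n$ with the following property. Let $d_0,\dots,d_m$ be positive integers with $\deg p\le2d_0$ and $\deg g_i\le 2d_i$. If $\se^\circ(\mg)\ne\emptyset$ and $p\ge0$ on $\se^\circ(\mg)$, then there is a nonzero $a\in\preo(\mg)_k$ with
\[
ap\in\preo(\mg)_k,\qquad k=C_n(d_0+d_1+\dots+d_m).
\]
\end{theorem}

Theorem~\ref{thm:upper} is the case $m=0$.

\begin{remark}
Suppose that $\se^\circ(\mg)$ is nonempty and dense in $\se(\mg)$. Then $\lambda$ is a lower bound for an objective $f$ on $\se(\mg)$ if and only if $f-\lambda$ has a certificate as in Theorem~\ref{thm:sets}. For each $\lambda$, this is a semidefinite feasibility problem. So the SOS hierarchy with a free multiplier is exact on every such instance, at a level linear in the degrees. The multiplier may vanish on $\se(\mg)$. We make no claim about the stronger form of the Positivstellensatz that controls these zeros.
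\end{remark}

\subsection{Varieties without real points}
We write line bundles additively.

\begin{definition}
A pair $(X,L)$ is \emph{admissible} if $X$ is a smooth connected complex subvariety of a projective space, defined over $\R$, the bundle $L$ is its hyperplane bundle, and $H^0(X,L-K_X)\neq0$.
\end{definition}

\begin{theorem}[Varieties, upper bound]\label{thm:var}
For every $n\ge1$ there is an integer $C_n$ with the following property. If $(X,L)$ is admissible of dimension $n$ and $X$ has no real point, then there are nonzero real sections $q_1,\dots,q_l\in H^0(X,C_nL)$, with $l\ge1$, such that $q_1^2+\dots+q_l^2=0$.
\end{theorem}

The proof has two halves. If there is no such relation, then $X$ carries a probability measure at whose typical points all real rational functions of low degree take nearly real values (Section~\ref{sec:measure}). We then show that such a measure forces a real point (Sections~\ref{sec:curves} and~\ref{sec:points}). Near a typical point there are coordinates of low degree in which $X$ is a branched cover with boundedly many sheets. Over a random line, the branch through our point behaves like a real curve. If $X$ has no real point, this branch must close up in an infinitesimal oval. Moving along the oval imposes one more random equation on the point and keeps the measure nearly real. After $n+1$ moves, there are more equations than dimensions.

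Several ideas come from elsewhere. Arguing with positive functionals follows \cite{BSV19}. Skoda's division theorem was applied to the effective Nullstellensatz by Brownawell \cite{Bro87}, and Bergman kernels were applied to Hermitian sums of squares by Catlin and D'Angelo \cite{CD99}. Our coordinates are built from Forster's isotropic position \cite{For02} and a random projection in the spirit of Hunt and Kaloshin \cite{HK99}. Sheets are separated by the usual peak-section method, and the oval is detected by a Sturm--Sylvester sign count.

\section{From varieties to polynomials}

\begin{proof}[Proof of Theorem~\ref{thm:sets}, assuming Theorem~\ref{thm:var}]
Put $d=\sum d_i$. Let $f_0,f_1,\dots,f_m$ be the homogenizations of $-p,g_1,\dots,g_m$ to degrees $2d_0,\dots,2d_m$. They are not simultaneously positive at any point of $\PP^n(\R)$, since this condition is open and fails on $\R^n$. Subtract a small positive definite form from each, and perturb generically. We obtain real forms $f_i'$, arbitrarily close to the $f_i$, that are nowhere simultaneously nonnegative and whose complex zero sets are smooth and meet transversally.

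Let $\pi:X\to\PP^n$ be the cover defined by $y_i^2=f_i'$, where $\deg y_i=d_i$. It is smooth and has no real point. The sections of $\pi^*\mathcal O(j)$ are the expressions $\sum_{I\subseteq\{0,\dots,m\}}a_Iy_I$ of weighted degree $j$, with uniquely determined forms $a_I$. In particular, $X$ is connected. The bundle $L=\pi^*\mathcal O(d)$ is very ample and $K_X=\pi^*\mathcal O(d-n-1)$, so $(X,L)$ is admissible.

Take the component with $I=\emptyset$ of the relation given by Theorem~\ref{thm:var}. It is an identity $\sum_If'_I\sigma_I=0$ between forms of degree $2C_nd$, where the $\sigma_I$ are sums of squares, not all zero. Normalize the tuple $(\sigma_I)$ and let $f_i'\to f_i$. Cones of sums of squares are closed, so such an identity holds for the $f_i$ too. After dehomogenizing, it reads $a'-pa=0$ with $a,a'\in\preo(\mg)_{C_nd}$. If $a=0$, then $a'=0$, and every $\sigma_I$ vanishes on the nonempty open set $\se^\circ(\mg)$. This is impossible.
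\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Giving generic values to $x_4,\dots,x_n$, we may assume that $n=3$. Let $\xi\in\{1,\dots,j\}^3$. If $\sigma(\xi)>0$, then the lowest-order term of $\sigma p_j$ at $\xi$ is a positive multiple of $\M$ in rescaled variables. This is impossible, as the lowest-order term of a sum of squares is a sum of squares. So if $\sigma=\sum b_i^2$, every $b_i$ vanishes on the grid. A nonzero polynomial with this property has degree at least $j$.
\end{proof}

\section{From sums of squares to measures}\label{sec:measure}
Let $(X,L)$ be admissible of dimension $n$. Fix a nonzero real section $\theta$ of $L-K_X$, and put $N=L^n$ and $h_k=h^0(kL)$. For $k\ge1$ we have
\begin{equation}\label{eq:hilbert}
N\binom{k-1}{n}\le h^0(K_X+kL)\le h_{k+1},\qquad h_k\le N\binom{k+n}{n}.
\end{equation}
The middle inequality is multiplication by $\theta$. The other two follow by induction on $n$ from the restriction sequence of a smooth hyperplane section; the first also uses adjunction and Kodaira vanishing.

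A \emph{tuple of degree $e$} is a finite sequence $G=(G_j)$ of sections of $eL$, not all zero. A \emph{pair} is a tuple of length two. Put $|G|^2=\sum|G_j|^2$ and
\[
\rho_G(p)=\frac{|\sum_jG_j(p)^2|}{|G(p)|^2}\in[0,1]\qquad(p\in X),
\]
with $\rho_G(p)=0$ if $G(p)=0$. Then $\rho_G(p)$ is close to $1$ exactly when the projective point $[G(p)]$ is defined and close to a real point. The following statement is proved in Section~\ref{sec:points}.

\begin{proposition}\label{prop:key}
For every $n\ge1$ there is an integer $e\ge1$ with the following property. Let $(X,L)$ be admissible of dimension $n$. If $X$ carries a probability measure $\mu$ with $\int\rho_G\,d\mu\ge1-1/e$ for every real pair $G$ of degree $e$, then $X$ has a real point.
\end{proposition}

The next lemma turns an inequality into an exact relation. Its cost does not depend on the length of the tuple.

\begin{lemma}\label{lem:skoda}
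Let $0<\delta<1$, and let $s$ be a real tuple of degree $k$ with $\rho_s\le1-\delta$ on $X$. Then there is a nontrivial relation $\sum q_i^2=0$ among real sections of $(mk+n+2)L$, where $m$ depends only on $n$ and $\delta$.
\end{lemma}

\begin{proof}
Give $(n+1)L$ the Fubini--Study metric. Let $E_j$ be the Euclidean space of real sections $F$ of $K_X+(jk+n+1)L$ for which $\|F\|^2=\int_X|F|^2|s|^{-2j}$ is finite. With $Q=\sum s_i^2$, every $F\in E_j$ satisfies
\[
\sum_i\|s_iF\|^2=\|F\|^2,\qquad \|QF\|\le(1-\delta)\|F\|.
\]
We have $E_0\ne0$ by \eqref{eq:hilbert}, so all $E_j$ are nonzero. Skoda's division theorem (\cite{Sko72}; see \cite[Ch.~VIII, \S9]{Dem12} for manifolds) states that for $j\ge n+2$, every $F\in E_j$ can be written as
\[
F=\sum_i s_iF_i,\qquad F_i\in E_{j-1},\qquad \sum_i\|F_i\|^2\le\frac{j-1}{j-1-n}\,\|F\|^2 .
\]
(The theorem gives complex $F_i$. Taking real parts does not increase the norms.) Choose $m\ge n+3$ so that $\gamma=(m-2)/(m-2-n)$ satisfies $(1-\delta)\gamma^{3/2}<1$.

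Suppose that there is no nontrivial relation among squares from $E_m$. By convex separation, there is a linear functional $\Lambda$ with $\Lambda(F^2)>0$ for all nonzero $F\in E_m$. Scale it so that the maximum of $\Lambda(F^2)$ on the unit sphere is $1$, attained at $F$. Then $|\Lambda(F'F'')|\le\|F'\|\|F''\|$ on $E_m$. Divide twice, to get $F=\sum_js_jF_j$ and $F_j=\sum_ls_lF_{jl}$. By the Cauchy--Schwarz inequality,
\begin{align*}
1&=\sum_{i,j}\Lambda\big((s_iF_j)(s_jF_i)\big)\le\sum_{i,j}\Lambda\big((s_iF_j)^2\big)=\sum_j\Lambda(QF_j^2)=\sum_{j,l}\Lambda\big((s_lF_j)(QF_{jl})\big)\\
&\le\Big(\sum_{j,l}\|s_lF_j\|^2\Big)^{1/2}\Big(\sum_{j,l}\|QF_{jl}\|^2\Big)^{1/2}\le(1-\delta)\gamma^{3/2}<1 .
\end{align*}
This is absurd, so a relation exists. Multiply it by $\theta^2$.
\end{proof}

\begin{lemma}\label{lem:measure}
Let $0<\delta<1$, and suppose that no real tuple $s$ of degree $k$ satisfies $\rho_s\le1-\delta$ on $X$. Then there is a probability measure $\mu$ on $X$ with
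$\int\rho_G\,d\mu\ge(1-\delta)h_{k-e}/h_k$
for every real tuple $G$ of degree $e\le k$.
\end{lemma}

\begin{proof}
View sections as functions on the set $\widehat X$ of unit vectors in the affine cone over $X$. For each real tuple $s$ of degree $k$, we can adjust the phase to find a point of $\widehat X$ where $\re\sum s_i^2-(1-\delta)|s|^2>0$. This expression is linear in the Gram matrix of $s$. By the minimax theorem, there is a measure $\nu$ on $\widehat X$ with
\begin{equation}\label{eq:nu}
\int\re(q^2)\,d\nu>(1-\delta)\int|q|^2\,d\nu\qquad\text{for all real }0\ne q\in H^0(kL).
\end{equation}
We may take $\nu$ invariant under conjugation. Then $H^0(kL)$ has a real orthonormal basis $q=(q_i)$ in $L^2(\nu)$. Let $\mu$ be the image on $X$ of $|q|^2\nu/h_k$.

Given $G$, let $q'$ be a real orthonormal basis of $H^0((k-e)L)$ in $L^2(|G|^2\nu)$. We claim that $|q'||G|\le|q|$ at every point $p$ with $G(p)\neq0$. Choose a section $a$ of norm one in $L^2(|G|^2\nu)$ with $|a(p)|=|q'(p)|$. The section $a\,\langle G,G(p)\rangle/|G(p)|$ has norm at most one in $L^2(\nu)$, so its modulus at $p$ is at most $|q(p)|$. This proves the claim. Summing \eqref{eq:nu} over the products $q_i'G_j$ now gives
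\[
h_k\int\rho_G\,d\mu\ge\int|q'|^2\,\Big|\sum_j G_j^2\Big|\,d\nu\ge\int\re\sum_{i,j}(q_i'G_j)^2\,d\nu\ge(1-\delta)h_{k-e}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
Take $e$ from Proposition~\ref{prop:key}, and let $\delta=1/(2e)$. By \eqref{eq:hilbert}, there is a $k$, depending only on $n$, with $h_{k-e}/h_k\ge1-\delta$. As $X$ has no real point, the conclusion of Lemma~\ref{lem:measure} fails. So Lemma~\ref{lem:skoda} applies, and we may take $C_n=mk+n+2$.
\end{proof}

\section{Infinitesimal ovals}\label{sec:curves}

\subsection{Residually real fields}
Fix a nonprincipal ultrafilter on $\mathbb N$. An object is \emph{internal} if it is the ultraproduct of a sequence of ordinary objects, and \emph{standard} if that sequence is constant. Ordinary theorems apply to internal objects term by term. The finite elements of the ultrapower $\sC$ form a valuation ring. Its residue map is the standard part $\st$, with values in $\C$. We write $a\approx b$ if $a-b$ is infinitesimal.

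Call $a\in\sC$ \emph{nearly real} if it is infinite or $\st a\in\R$. Call a subfield $\bk\subseteq\sC$ \emph{residually real} if all its elements are nearly real. This property survives the adjunction of finite elements whose standard parts are real and algebraically independent over the residue field of $\bk$, since the valuation then extends as a Gauss valuation.

\begin{lemma}\label{lem:field}
Let $\bk\subseteq\sC$ be residually real. There are a spherically complete immediate extension $\bC$ of $\sC$ and a real closed subfield $\bR\supseteq\bk$ with residue field $\R$, such that $\bC=\bR(i)$.
\end{lemma}

\begin{proof}
Let $R\supseteq\bk$ be a maximal residually real subfield of $\sC$. Its value group is that of $\sC$. Otherwise there is a missing value $\gamma$ that either has no positive multiple in the value group of $R$, or has a prime multiple $l\gamma$ in it. We could then adjoin an element of value $\gamma$, respectively an $l$th root of an element of value $l\gamma$, without changing the residue field.

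The residue field of $R$ is $\R$. Indeed, a missing transcendental number could be adjoined as above. For a missing algebraic number, we could lift its minimal polynomial and adjoin the corresponding root. Thus $\sC$ is an immediate extension of $R(i)$.

Let $\bR$ be a maximal immediate extension of $R$. It is henselian with divisible value group and residue field $\R$, hence real closed. The field $\bC=\bR(i)$ is a maximal immediate extension of $R(i)$. In residue characteristic zero, such an extension is spherically complete and unique up to isomorphism \cite{Kap42}. So $\sC$ embeds in $\bC$ over $R(i)$.
\end{proof}

Let $\bO$ be the valuation ring of $\bC$. For a prime ideal $\fp\subset\bO$, the field $\bC_\fp=\bO_\fp/\fp$ equals $\bR_\fp(i)$, where $\bR_\fp$ is the corresponding residue field of $\bR$. The field $\bR_\fp$ is real closed.

\subsection{The oval lemma}
Let $\cH$ be the ring of internal holomorphic functions of $t$ that have finite values on some standard disc around $0$. Each $a\in\cH$ has a standard part $\st a$, which is a holomorphic germ. If $\st a\ne0$, then by Hurwitz's theorem
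\begin{equation}\label{eq:weier}
a=(\text{unit of }\cH)\cdot\prod_{j=1}^{\ord_0\st a}(t-t_j),\qquad t_j\approx0 .
\end{equation}
Taylor series are always taken with finite indices only. They give a homomorphism $\cH\to\bO[[t]]$.

Consider the following data. Let $b\in\cH$ with $\st b\ne0$. Let $P\in\cH[1/b][Z]$ be monic of finite degree $\ell$, with $P^\sharp:=b^\ell P(Z/b)\in\cH[Z]$. Let $\Delta$ be the discriminant of $P^\sharp$, and let $r$ be a finite integer with $\ord_0\st\Delta<r$. Implicit differentiation gives a polynomial $\Phi\in\cH[1/(b\Delta)][Z]$ such that
\[
\Phi(t,y)=y^{(r)}y^{(r+1)}\qquad\text{for every root }y(t)\text{ of }P .
\]
Finally, let $D\in\cH$ be a multiple of $b\Delta$ with $\st D\ne0$, and let $Q_1,\dots,Q_l\in\cH[1/D][Z]$.

\begin{lemma}\label{lem:oval}
Assume the following.
\begin{enumerate}[label=(\roman*)]
\item For small real $t\ne0$, the polynomial $(\st P)(t,\cdot)$ has no real root.
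\item $P$ has a root $y$ such that $y$ and all $Q_j(t,y)$ are internal holomorphic germs at $0$, whose Taylor coefficients generate a residually real field $\bk$.
\end{enumerate}
Then for every $\tau\in{}^*[0,1]$ with standard part outside a countable set, there are $t_0\approx0$ with $D(t_0)\ne0$ and roots $y_0,y_1$ of $P(t_0,\cdot)$ such that
\[
\Phi(t_0,y_1)=\tau,\qquad\Phi(t_0,y_0)\approx\tau,\qquad\text{all }Q_j(t_0,y_0)\text{ are nearly real}.
\]
\end{lemma}

\begin{proof}
Suppose not. As $\bk$ is countable, the conclusion fails for a sequence $\tau_1,\tau_2,\dots$ whose standard parts are algebraically independent over the residue field of $\bk$. Apply Lemma~\ref{lem:field} to $\bk(\tau_1,\tau_2,\dots)$. We will show that the conclusion holds for all but finitely many $\tau_j$.

Call a prime $\fp\subset\bO$ \emph{good} if, after a substitution $t=\pm w^M$, the image of $P$ over $\bC_\fp((t))$ has a root $y\in\bR_\fp((w))$ with all $Q_j(t,y)\in\bR_\fp((w))$. The zero ideal is good by (ii). The maximal ideal is not good by (i), since the Puiseux roots of $\st P$ converge.

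\medskip\noindent\emph{Step 1: If $\fp\subset\fq$, the prime $\fp$ is good, and no zero of $D$ lies in $\fq\setminus\fp$, then $\fq$ is good.}
Put $V=\bO_\fq/\fp$. Choose radii $r_1\in\fp$ and $r_2\notin\fq$ so that $D$ has no zero in $r_1<|t|\le r_2$. We may assume that $\ell!$ divides $M$. On this annulus, the roots of $P^\sharp$ are then finite single-valued functions of $w$. Expand them in Laurent series. By Cauchy's estimates, the coefficients of the nonnegative parts lie in $\bO_\fq$, and the negative parts are bounded on $|t|=r_2$ by an element of $\fp$. So the nonnegative parts give a complete factorization of $P^\sharp$ over $V[[w]]$. By \eqref{eq:weier}, the image of $D$ is a power of $t$ times a unit of $V[[t]]$. Hence $y$ and all $Q_j(t,y)$ have coefficients in $V$, and we can reduce them modulo $\fq$.

\medskip
The primes are totally ordered, and $D$ has finitely many infinitesimal zeros. By Step~1, there is therefore a nonzero infinitesimal $t_*$ such that $\fp=\bigcap_j(t_*^j)$ is good and $\fq=\sqrt{(t_*)}$ is not. Now $V=\bO_\fq/\fp$ is a complete valuation ring of rank one, with fraction field $\bC_\fp$ and residue field $\bC_\fq$. Write $\|\cdot\|$ for its absolute value. In Steps 2--4, \emph{real} refers to $\bR_\fp$ and $\bR_\fq$.

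\medskip\noindent\emph{Step 2: A real factor of $P$.}
Let $y$ be a root showing that $\fp$ is good. Let $P_1$ be its minimal polynomial over the fraction field $\mathcal K$ of $V[[t]]$. Conjugation preserves $\mathcal K$ and fixes $y$ and $Q_j(t,y)$. So $P_1$ and the remainders of the $Q_j$ modulo $P_1$ are real.

The ring $V[[t]]$ is integrally closed, because $V$ is completely integrally closed \cite[Ch.~V, \S1.4]{Bou72}. Since $by$ is integral, $P_1$ and the remainders have coefficients in $V[[t]][1/D]$. They can thus be reduced modulo $\fq$. The reduction $\widetilde P_1$ is separable. It has no real Puiseux root for either sign of $t$, because $\fq$ is not good.

\medskip\noindent\emph{Step 3: Counting signs.}
For $\alpha\in\bR_\fp$ with $\|\alpha\|<1$, expansion at $\alpha$ embeds $\mathcal K$ in $\bC_\fp((t-\alpha))$. For a real $H\in\mathcal K[Z]$, let $S_H(\alpha^\pm)$ be the sum of the signs of $H$ at those roots of $P_1$ that are real Puiseux series in $\pm(t-\alpha)$. By the Hermite--Sylvester theorem \cite[\S4.3]{BPR06}, this is the signature of the trace form $x\mapsto\operatorname{Tr}(Hx^2)$. So it is the sum of the signs at $\alpha^\pm$ of finitely many fixed real elements of $\mathcal K$.

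Let $\beta>0$ with $\|\beta\|<1$. By Weierstrass preparation, on the disc $\|t\|\le\|\beta\|$ each of these elements is a rational function times a series with values congruent to $1$. Hence
\begin{equation}\label{eq:jumps}
S_H(\beta^-)-S_H((-\beta)^+)=\sum_{-\beta<\alpha<\beta}\big(S_H(\alpha^+)-S_H(\alpha^-)\big),
\end{equation}
with finitely many nonzero terms.

We claim that both terms on the left vanish, for every $H$, if $\|\beta\|$ is close to $1$. The trace form with $H=1$ has nondegenerate reduction. After a rational change of basis, its leading principal minors are ratios of real series with nonzero reduction. For $\|\beta\|$ close to $1$, such a series is dominated at $\pm\beta$ by its first term with a unit coefficient. So the signs of the minors at $\pm\beta$ are the signs of their reductions at $0^\pm$. By Step~2, $P_1$ then has no real roots at $\beta^-$ or at $(-\beta)^+$. This proves the claim, and we fix such a $\beta$.

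\medskip\noindent\emph{Step 4: Solving $\Phi=\tau$.}
Call a Puiseux root at $\alpha$ \emph{singular} if it is not a power series in $t-\alpha$. We have $S_1(0^+)+S_1(0^-)>0$, so $S_1$ jumps somewhere in $(-\beta,\beta)$. Power series roots contribute equally on both sides. Hence $P_1$ has a singular real root at some $\alpha\in(-\beta,\beta)$.

For every singular root $y$, the derivative $y^{(r)}$ has negative order. This is clear if $y$ has negative order. Otherwise, the first non-integral exponent of $y$ equals $\ord(y-y_*)$ for a Galois conjugate $y_*$. It is therefore at most $\ord_\alpha\Delta$, which is less than $r$ by \eqref{eq:weier}.

It follows that at a singular real root, $\Phi=\frac12\big((y^{(r)})^2\big)'$ has negative order, is positive at $\alpha^-$, and is negative at $\alpha^+$. Apply \eqref{eq:jumps} to the remainder of $\Phi-\tau$ modulo $P_1$, where $\tau=\tau_j$. Each singular real root contributes $-1$, there is at least one of them, and the total is zero. A power series root contributes zero unless $\Phi-\tau$ vanishes on it at $\alpha$. So $P_1$ has a real power series root $y_\alpha$ at some real $\alpha$ on which $\Phi$ takes the value $\tau$ at $t=\alpha$.

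\medskip\noindent\emph{Step 5: Lifting the solution.}
There are finitely many power series roots at zeros of $D$. So $D(\alpha)\ne0$ for all but finitely many $\tau_j$. Consider the product of $\Phi(t,y)-\tau$ over all roots $y$ of $P$. It lies in $\cH[1/D]$ and is monic in $\tau$ up to sign, so its standard part is nonzero for all but finitely many $\tau_j$. Its image vanishes at $\alpha$. By \eqref{eq:weier}, it has a zero $t_0\approx0$ in $\sC$ that reduces to $\alpha$ modulo $\fp$. This gives $y_1$.

By Taylor's formula, $a(t_0)$ reduces to $a(\alpha)$ for every $a\in\cH$. So $D(t_0)\notin\fp$, and some root $y_0$ of $P(t_0,\cdot)$ reduces to $y_\alpha(\alpha)$. Then $\Phi(t_0,y_0)\equiv\tau$ modulo $\fp$. By Step~2, each $Q_j(t_0,y_0)$ is congruent modulo $\fp$ to an element of $\bR$, so it is nearly real.
\end{proof}

\section{From measures to real points}\label{sec:points}
Suppose that Proposition~\ref{prop:key} fails for some $n$, and choose a counterexample for every $e$. The function $\rho_G(p)$ is lower semicontinuous in $(G,p)$, and the pairs of a given degree form a compact set up to scaling. At the cost of replacing $1/e$ by $2/e$, we may therefore take each measure uniform on a finite family of points. The inequality passes to pairs of lower degree, since $\rho_{aG}\le\rho_G$ for every section $a$.

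Form the ultraproduct. It is an internal admissible pair $(X,L)$ of dimension $n$ without real points. The number $N=L^n$ may be infinite. From now on, \emph{all tuples are internal and have finite degree}, though their length may be infinite.

\subsection{Nearly real random points}
A \emph{random point} is an internal map $z:\Omega\to X$ on a hyperfinite set. We give $\Omega$ its Loeb measure, the countably additive extension of the standard part of normalized counting measure. We use three facts \cite{Cut00}. Every measurable set differs from an internal set by a null set. Fubini's theorem holds on hyperfinite products. On an infinitely fine grid in $[0,1]^m$, the map $\st$ sends Loeb measure to Lebesgue measure.

To \emph{restrict} $z$ is to pass to an internal subset of positive measure. If one of countably many internal conditions holds almost surely (a.s.), we can restrict so that a single one holds everywhere.

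Call $z$ \emph{nearly real} if, for each real pair $G$, we have $\rho_G(z)\approx1$ a.s. Our counterexamples provide such a $z$. The property is preserved by restriction. By lower semicontinuity, applied to all degrees up to some infinite integer, it is also preserved by sufficiently small internal perturbations of $z$.

Let $\F$ be the field of ratios of real sections of equal finite degree. If $F_j=G_j/G_0$, then $\theta\,G_0^{n+1}\,dF_1\wedge\dots\wedge dF_n$ is a section of finite degree. Hence $\F$ is closed under the derivations $\partial/\partial u_j$ whenever $u_1,\dots,u_n\in\F$ and $du:=du_1\wedge\dots\wedge du_n\ne0$. If $z$ is nearly real, then each nonzero real section is a.s.\ nonzero at $z$. Moreover, evaluation at $z$ a.s.\ maps any given countable subfield of $\F$ onto a residually real field.

For a tuple $s$ without base points, let $d_s(p,p')\in[0,\pi/2]$ be the angle between $[s(p)]$ and $[s(p')]$, and let $\omega_s=dd^c\log|s|$. Note that $N^{-1}\int_X\omega_s^n$ is finite. We use Bishop's theorem \cite{Bis64} in the following form: the standard part of an internal closed analytic set of pure dimension $n$ and finite volume, in a standard open subset of a product of projective spaces, is analytic of pure dimension $n$.

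\subsection{Cells of bounded complexity}

\begin{lemma}\label{lem:cells}
Let $z$ be nearly real, and let $s'$ be a tuple without base points. After perturbing and restricting $z$, there are tuples $s$ and $U$ without base points and a standard $c>0$ with the following properties. The tuple $U$ is real of finite length, $d_s\ge d_{s'}$, and:
\begin{enumerate}[label=(\alph*)]
\item if $\lambda$ is an internal positive measure on $X$ with $\lambda(X)/N$ finite, then $\lambda(\{d_s(\cdot,z)<1\})$ is a.s.\ finite;
\item $U$ maps $T^\circ(z):=\{d_s(\cdot,z)<\frac12,\ d_U(\cdot,z)<c\}$ properly into the open ball of radius $c$ around $[U(z)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h=h_{n+2}$, so that $h\ge N$ by \eqref{eq:hilbert}. A nonzero real section of degree $n+2$ can be made to vanish at any $\lfloor(h-1)/2\rfloor$ points, so $|\Omega|>h$. Evaluate a basis of $H^0((n+2)L)$ at the points $z(\omega)$ to get unit vectors $x_\omega\in\C^h$. Perturb $z$ so that any $h$ of them are linearly independent.

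Following \cite{For02}, minimize $\sum_\omega\log(x_\omega^*Hx_\omega)$ over positive definite $H$ with $\det H=1$. If $H$ has eigenvalues $\lambda_1\le\dots\le\lambda_h$, then by general position the $j$th smallest of the numbers $x_\omega^*Hx_\omega$ is at least a fixed multiple of $\lambda_{\min(j,h)}$. So the minimum is attained. The first-order condition gives a basis $s^0$ for which the corresponding unit vectors satisfy $\E\,xx^*=I/h$. Thus $\E\cos^2d_{s^0}(p,z)=1/h$ for all $p\in X$. Let $s=s^0\otimes s'$. Then $d_s\ge\max(d_{s^0},d_{s'})$, and the expectation of the quantity in (a) is at most $\lambda(X)/(h\cos^21)$. This proves (a).

Restrict $z$ so that the $\omega_s$-volume of $\{d_s(\cdot,z)<1\}$ has a standard bound. By Lelong's inequality, a ball of small radius $\e$ centered on $X$ has volume at least $c_n\e^{2n}$, whatever the length of $s$. For a given value of $z$, let $\mathcal N$ be the set of unit vectors in the planes $\operatorname{span}(s(z),s(p))$ with $d_s(p,z)=\frac12$. Then $\mathcal N$ has $\e$-nets of size at most $C\e^{-2n-4}$, with $C$ standard.

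Let $\Gamma$ be a complex Gaussian matrix with $2n+5$ rows. Dudley's entropy bound \cite{Dud67} gives a standard $C_1$ such that
\[
\E\sup_{a\in\mathcal N}|\Gamma a|\le C_1,\qquad \E\sup_{a,a'\in\mathcal N,\ |a-a'|\le\e}|\Gamma a-\Gamma a'|\le C_1\sqrt\e .
\]
For a fixed unit vector $a$, the probability that $|\Gamma a|\le20C_1\sqrt\e$ is $O(\e^{2n+5})$. Take a union bound over the net, with $\e$ small and standard. With probability at least $\frac12$, we get $10C_1\sqrt\e\le|\Gamma a|\le10C_1$ on $\mathcal N$. So we can fix $\Gamma$, with $U'=\Gamma s$ free of base points, and restrict $z$ so that
\[
d_s(p,z)=\tfrac12\quad\Longrightarrow\quad d_{U'}(p,z)\ge c
\]
for a standard $c>0$. The tensor product of $U'$ with its conjugate tuple is unitarily equivalent to a real tuple $U$. Since $d_U\ge d_{U'}$, we obtain (b).
\end{proof}

In the next lemma, $U_0$ is a coordinate of $U$. Multiplying a pair $G$ by a real section can only lower $\rho_G$. We therefore consider only pairs whose degree is a multiple of that of $U_0$, and regard their entries as functions by dividing by a power of $U_0$.

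\begin{lemma}\label{lem:coord}
In Lemma~\ref{lem:cells}, after further restriction, there are $u=(u_1,\dots,u_n)\in\F^n$, $Y\in\F$ and a standard ball $B\subset\C^n$ with real center, such that $u(z)\in\frac14B$ and the component $T$ of $u^{-1}(B)\subseteq\{U_0\ne0\}$ containing $z$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $T\subseteq T^\circ(z)$, and $u:T\to B$ is proper of a fixed finite degree $\ell$. We write $T_x$ for its fibers, counted with multiplicity.
\item For each pair $G$, there is a.s.\ a zero-free holomorphic function $E$ on $\frac12B$ such that the coefficients of the binary form $E(x)\prod_{p\in T_x}(G_0(p)Z_1-G_1(p)Z_0)$ have finite values, and their standard parts are not all identically zero.
\item A.s., $P(x,Z)=\prod_{p\in T_x}(Z-Y(p))$ has a standard part, with meromorphic coefficients on $\frac12B$. For real $x$ outside a proper analytic subset, $(\st P)(x,\cdot)$ has distinct roots, none of them real.
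\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:cells} and Bishop's theorem, the standard part $A$ of $U(T^\circ(z))$ is a.s.\ analytic of dimension $n$ near the real point $a=\st[U(z)]$. Work in an affine chart $U_0\neq0$ containing $a$. Choose a rational linear map $\Lambda$ to $\C^n$ such that $a$ is isolated in its fiber on $A$. Next choose a small ball $B_1\ni a$ such that this fiber misses $A\cap\partial B_1$. Finally choose a ball $B$, with $\Lambda a\in\frac14B$, whose closure misses $\Lambda(A\cap\partial B_1)$. Put $u=\Lambda(U/U_0)$. Then $T^\circ(z)\cap U^{-1}(B_1)\cap u^{-1}(B)$ is open and closed in $u^{-1}(B)$, and proper over $B$. On it, the pullback of the Euclidean K\"ahler form is at most a finite multiple of $\omega_U$. So the degree is a.s.\ finite by Lemma~\ref{lem:cells}(a). The balls can be taken with centers in $\mathbb Q$-points and rational radii. There are then countably many choices, and we restrict to one of them.

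(b) The function $\psi(x)=\sum_{p\in T_x}\log|G(p)|$ is plurisubharmonic on $B$. The mass of $dd^c\psi$ is a.s.\ finite, by Lemma~\ref{lem:cells}(a) applied to $dd^c\log|G|\wedge\omega_U^{n-1}$. A closed positive $(1,1)$-current on $B$ has a potential on $\frac34B$ whose $L^1$ norm is at most a constant times its mass; this follows from the $dd^c$-lemma and the closed graph theorem. Hence there is a zero-free holomorphic $E$ such that $\psi+\log|E|$ has finite $L^1$ norm on $\frac34B$. On $\frac12B$, the function $|E|e^\psi$ is then finite and not everywhere infinitesimal. It is comparable to the norm of the coefficient vector in (b).

(c) Apply (b) to the pair $(J,0)$, where $J$ is the Jacobian section of $u$. The branch locus of $T$ over $\frac12B$ lies in the zero set of a finite holomorphic function with nonzero standard part. After restriction, $T$ is therefore unramified over a fixed standard ball $B'\subset\frac12B$, with real center $x_0$ and radius $r_0$.

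As $z$ varies, the sets $\widehat T=T\cup\overline T$ are equal or disjoint. Conjugation permutes their sheets over $B'$. It fixes no sheet, since a fixed sheet would have a real point over $x_0$. To the sheets $S$ of each $\widehat T$, assign distinct numbers $a_S\in\{\pm i,\dots,\pm\ell i\}$ with $a_{\overline S}=-a_S$. Let $w_S^2$ be the proportion of $\omega\in\Omega$ with $z(\omega)\in\widehat T$, so that $\sum_Sw_S^2\le2\ell$. Take a radial cutoff $\chi$ supported in $B'$ and equal to $1$ on $\frac12B'$. For $j=0,1$, define $\eta_j=w_Sa_S^j\chi(u)\,du$ on each sheet $S$, and $\eta_j=0$ elsewhere.

Let $\varphi=m\log(1+|u-x_0|^2)$, where $m$ is a standard integer. By H\"ormander's estimate on the Stein manifold $\{U_0\ne0\}$ \cite[Ch.~VIII, \S6]{Dem12}, there are $(n,0)$-forms $\xi_j$ with $\bar\partial\xi_j=\bar\partial\eta_j$ and
\[
\int|\xi_j|^2e^{-\varphi}\le\int|\bar\partial\eta_j|^2_{i\partial\bar\partial\varphi}\,e^{-\varphi}\le C(1+r_0^2/4)^{-m}.
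\]
Here $C$ is standard and independent of $m$. We may take $\xi_j$ invariant under conjugation. The holomorphic section $\theta U_0^m(\eta_j-\xi_j)$ is square integrable, so it extends to a real section of finite degree on $X$. Thus $Y=(\eta_1-\xi_1)/(\eta_0-\xi_0)$ lies in $\F$ once its denominator is nonzero. The $\xi_j$ are holomorphic on the sheets over $\frac12B'$, and the mean value inequality gives
\[
\sum_S\ \sup_{S\cap u^{-1}(\frac18B')}|\xi_j/du|^2\le C'\Big(\frac{1+r_0^2/16}{1+r_0^2/4}\Big)^m .
\]
Take $m$ large. By Markov's inequality, with probability at least $\frac12$ we have $|Y-a_S|<\frac1{10}$ over $\frac18B'$, on all sheets of $\widehat T$. Restrict to this event.

Now apply (b) to the pair defining $Y$. Since $Y$ is finite on $T$ over $\frac18B'$, the coefficient of $Z_1^\ell$ has nonzero standard part. So $\st P$ exists, and so does the standard part of the analogous polynomial for $\widehat T$. The latter has distinct roots over $\frac18B'$, and hence outside a proper analytic subset. For real $x$, conjugation acts without fixed points on $\widehat T_x$, and $Y(\bar p)=\overline{Y(p)}$. If the numbers $\st Y(p)$, $p\in\widehat T_x$, are distinct, then none of them can be real.
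\end{proof}

\subsection{Imposing a random equation}
Let $\mathcal G$ be an infinitely fine grid in $[0,1]^{n+1}$. We write its points as $(v,\tau)$, with $v=(v_1,\dots,v_n)$.

\begin{lemma}\label{lem:move}
Let $z:\Omega\to X$ be nearly real, and let $s'$ be a tuple without base points. There are an internal set $\Omega'\subseteq\Omega\times\mathcal G$ of positive measure, a nearly real $z':\Omega'\to X$, and finitely many $F_\beta\in\F$ indexed by multi-indices, such that a.s.\ on $\Omega'$,
\[
d_{s'}(z',z)\approx0,\qquad\sum_\beta v^\beta F_\beta(z')\approx\tau .
\]
\end{lemma}

\begin{proof}
Apply Lemmas~\ref{lem:cells} and~\ref{lem:coord}, with a perturbation that is infinitesimal for $d_{s'}$. Let $b(x)$ be the coefficient of $Z_1^\ell$ in Lemma~\ref{lem:coord}(b) for the pair defining $Y$. Let $\Delta(x)$ be the discriminant of $b^\ell P(x,Z/b)$. Both are finite with nonzero standard part. After restriction, there is a standard $r$ such that some Taylor coefficient of $\Delta$ at $u(z)$, of order less than $r$, has modulus at least $1/r$. With $\partial_v=\sum v_j\,\partial/\partial u_j$, define the $F_\beta\in\F$ by
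\[
\Phi_v:=(\partial_v^rY)(\partial_v^{r+1}Y)=\sum_{|\beta|=2r+1}v^\beta F_\beta .
\]

Consider the points $x=u(z)+tv$, with $t$ in a fixed small standard disc. Call $p\in T_x$ a \emph{candidate} for $(\omega,v,\tau)$ if $b(x)\Delta(x)\ne0$ and $\Phi_v=\tau$ at some point of $T_x$. Such values of $t$ are zeros of $\prod_{p\in T_x}(\Phi_v(p)-\tau)$. For almost all $(v,\tau)$, this function has a nonzero standard part on a larger disc. So the number of candidates is a.s.\ finite.

\medskip\noindent\emph{Claim. Given finitely many real pairs, there is a.s.\ a candidate $p$ with}
\begin{equation}\label{eq:cand}
d_{s'}(p,z)\approx0,\qquad\Phi_v(p)\approx\tau,\qquad\rho_G(p)\approx1\ \text{ for each of the given pairs }G.
\end{equation}

Let $\F_0\subseteq\F$ be the countable field generated by $Y$, the ratios of the entries of the given pairs, and all their partial derivatives with respect to $u$. Fix $\omega$ such that $u$ is unramified at $z$, evaluation at $z$ makes $\F_0$ residually real, and the conclusions of Lemma~\ref{lem:coord} hold for the given pairs. Replace each $G_0$ by $G_0+aG_1$, for a suitable integer $a$, so that $D_G(x)=E(x)\prod_{p\in T_x}G_0(p)$ has nonzero standard part. This does not affect \eqref{eq:cand}. Put $D=b\Delta\prod_GD_G$. The functions $bY$ and $D_GG_1/G_0$ are finite on $T$ over $\frac12B$. By Lagrange interpolation on the fibers, $G_1/G_0=Q_G(u,Y)$, where the coefficients of the polynomial $Q_G$ become finite holomorphic functions after multiplication by a power of $D$.

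Restrict all of this to the line $u(z)+tv$. For $\st v$ outside a Lebesgue null set, the following hold:
\begin{itemize}
\item $\st D\ne0$ on the line, and $\ord_0\st\Delta<r$;
\item the real line $\st u(z)+t\st v$ is not contained in the exceptional set of Lemma~\ref{lem:coord}(c);
\item the numbers $\st v_j$ are algebraically independent over the residue field of $\F_0$ at $z$.
\end{itemize}
On the branch through $z$, the Taylor coefficients of $F\in\F_0$ are $\partial_v^jF(z)/j!$. By the last item, they generate a residually real field.

Pull $T$ back to a small standard disc in $t$, and let $T'$ be the component containing $z$. Choose the disc so that the degree of $T'$ is minimal. Then every finite holomorphic function $f$ on $T$ satisfies $f(p)\approx f(z)$ at all $p\in T'$ with $t(p)\approx0$. Indeed, the characteristic polynomial of $f$ on $T'$ has coefficients in $\cH$. If its standard part had two distinct roots at $t=0$, then $T'$ would split over a smaller standard disc. Taking $f=\langle s'(\cdot),a\rangle/\langle s'(\cdot),s'(z)\rangle$ with $|a|=|s'(z)|$, we find that $d_{s'}(p,z)\approx0$ for all such $p$.

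Now apply Lemma~\ref{lem:oval} to the factor of $P$ belonging to $T'$ and to the $Q_G$. The discriminant attached to this factor divides $\Delta$, so the same $r$ and $D$ can be used. For $\st\tau$ outside a countable set, we get a point $p=(t_0,y_0)\in T'$ which is a candidate. It satisfies $G_0(p)\ne0$, because $D(t_0)\ne0$, and $G_1(p)/G_0(p)$ is nearly real. So \eqref{eq:cand} holds, and the claim follows from Fubini's theorem.

\medskip
It remains to serve all pairs at once. Restrict $\Omega\times\mathcal G$ so that the number of candidates has a standard bound. The set $\mathcal C$ of all $(\omega,v,\tau,p)$ with $p$ a candidate then has finite Loeb measure, when each element has weight $1/|\Omega\times\mathcal G|$. For a countable family of pairs, consider the subset of $\mathcal C$ on which \eqref{eq:cand} holds for all its members. The infimum of the measures of these subsets is attained, by the union of a minimizing sequence of families. Let $\mathcal C_0$ be a minimizer.

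By minimality, each further pair satisfies \eqref{eq:cand} almost everywhere on $\mathcal C_0$. By the claim, and because the fibers are finite, $\mathcal C_0$ meets almost every fiber over the restricted $\Omega\times\mathcal G$. Replace $\mathcal C_0$ by an internal set that differs from it by a null set. Let $\Omega'$ be its projection, and let $z'$ be an internal choice of one point in each fiber.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}
Start from a nearly real $z_0:\Omega_0\to X$, and apply Lemma~\ref{lem:cells} to obtain $s$, $U$ and $T^\circ(z_0)$. For $j=1,\dots,n+1$, apply Lemma~\ref{lem:move} to $z_{j-1}$ and the tuple $s\otimes U\otimes W^1\otimes\dots\otimes W^{j-1}$. This gives a random point $z_j$ on $\Omega_j\subseteq\Omega_{j-1}\times\mathcal G$, and we define the tuple $W^j$ as follows. Write the functions produced by the lemma as $F_\beta=W^j_\beta/W^j_*$, and restrict so that $W^j_*(z_j)\ne0$ everywhere. To the sections $W^j_*,W^j_\beta$, append $n+1$ sections without common zero, scaled to be infinitesimal relative to $W^j_*$ at all values of $z_j$. Then $W^j$ has finite length and no base points.

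The set $\Omega_{n+1}$ has positive measure in $\Omega_0\times\mathcal G^{n+1}$. Consider the map $\Psi=([U],[W^1],\dots,[W^{n+1}])$ to a product of projective spaces. By Lemma~\ref{lem:cells} and Bishop's theorem, for almost all $\omega\in\Omega_0$, the standard part of $\Psi(T^\circ(z_0))$ is analytic of dimension $n$ over the ball of radius $c/2$ around $\st[U(z_0)]$. Let $A_\omega$ be its open subset where, for each $j$, the coordinates $W^j_*,W^j_\beta$ do not all vanish. This set depends only on $\omega$.

Each move is infinitesimal for $s$, for $U$ and for all earlier $W^j$. Hence, a.s.\ on $\Omega_{n+1}$, the point $\st\Psi(z_{n+1})$ lies in $A_\omega$ and satisfies
\begin{equation}\label{eq:final}
\sum_\beta(\st v^j)^\beta\,W^j_\beta=(\st\tau^j)\,W^j_*\qquad(j=1,\dots,n+1),
\end{equation}
where $(v^j,\tau^j)$ are the parameters of the $j$th move.

On the other hand, fix any analytic subset of $A_\omega$. For Lebesgue almost all parameters, the $j$th equation does not hold identically on any of its countably many irreducible components. So each equation lowers the dimension. As $\dim A_\omega\le n$, the system \eqref{eq:final} has a solution in $A_\omega$ only for a null set of parameters. By Fubini's theorem, $\Omega_{n+1}$ has measure zero. This contradiction proves Proposition~\ref{prop:key}, and with it Theorems~\ref{thm:var}, \ref{thm:sets} and~\ref{thm:upper}. \qed

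\end{document}
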